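# Strong exceptional collections on blow-ups, and King's conjecture in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every smooth projective rational surface has a full strong exceptional collection of vector bundles. This proves Orlov's form of King's conjecture for toric surfaces. The method is a blow-up theorem valid in all dimensions. It also applies to $\overline M_{0,n}$ and to Efimov's Fano counterexamples to King's conjecture. Large rank is unavoidable: on an explicit sequence of toric surfaces, the ranks must grow exponentially in the Picard number. Finally, every smooth complete toric variety has a full strong exceptional collection in its equivariant derived category for a suitable finite subgroup of the torus.

## 1. Introduction

We work over an algebraically closed field $k$ and write $D(X)=D^b(\operatorname{coh}X)$. Varieties are connected, smooth and projective unless stated otherwise. An exceptional collection $(E_1,\dots,E_n)$ is *strong* if $\operatorname{Hom}^p(E_i,E_j)=0$ for all $p\ne0$, and *full* if it generates $D(X)$. A full strong collection identifies $D(X)$ with the derived category of a quiver with relations and without oriented cycles. A *tilting bundle* is a vector bundle with no higher self-extensions whose direct summands generate $D(X)$.

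### Previous results

Perling's study of cohomology vanishing [Pe] was motivated by King's conjecture [Ki] that every smooth complete toric variety has a full strong exceptional collection of line bundles. Hille and Perling disproved it for a surface [HP1]. Michałek gave further counterexamples [Mi], and Efimov gave Fano counterexamples [Ef]. Orlov then conjectured that every smooth projective toric variety, or toric Deligne–Mumford stack, has a full strong exceptional collection of arbitrary objects [Ef, §1].

The main positive results are these.

* Projective toric varieties have full exceptional collections [Ka1], and so does $\overline M_{0,n}$ [MS, CT]. Such collections persist under projective bundles, and under blow-ups whose centres have them [Or]. These results do not give strongness.
* Strong collections exist on towers of projective bundles [CM], and on toric Fano stacks of dimension or Picard number at most two [BH]. They also exist on surfaces obtained from a Hirzebruch surface by at most two rounds of blow-ups [HP2].
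* Every rational surface has a tilting bundle [HP3]. Its summands are in general not exceptional.
* King's conjecture holds if $D(X)$ is replaced by the larger Cox category [B+].

To my knowledge, Orlov's conjecture was open even for toric surfaces.

### New results

Let $\mathcal C$ be the smallest class of varieties that contains the point and is closed under:

* projectivizations of vector bundles;
* products;
* blowing up a smooth connected subvariety that has a full strong exceptional collection of vector bundles.

**Theorem A.** *Every member of $\mathcal C$ has a full strong exceptional collection of vector bundles. The class $\mathcal C$ contains:*

1. *every smooth projective rational surface;*
2. *the moduli space $\overline M_{0,n}$, for every $n\geq 3$;*
3. *the counterexamples to King's conjecture in [Mi] and [Ef];*
4. *for each complete toric variety $X$, a toric variety with a birational toric morphism to $X$.*

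**Theorem B.** *If $X$ and a smooth connected subvariety $Z\subset X$ have tilting bundles, then so does $\operatorname{Bl}_ZX$.*

In the next two theorems $k=\mathbb C$. The first shows that King's conjecture fails for every fixed bound on the rank.

**Theorem C.** *Let $X_n$ be the toric surface with rays*
$$(1,0),(1,1),\dots,(1,n),(0,1),(-1,0),(0,-1).$$
*A strong exceptional collection of vector bundles of rank at most $r$ on $X_n$ has at most $160(1+\log_2r)$ members, independently of $n$. Hence every full strong exceptional collection of bundles on $X_n$ contains one of rank at least $2^{(n+4)/160-1}$.*

**Theorem D.** *Let $X$ be a smooth complete toric variety, not necessarily projective, with torus $T$. For all sufficiently divisible $m$, the category $D([X/T[m]])$ has a full strong exceptional collection. Here $T[m]$ is the $m$-torsion subgroup.*

We do not prove Orlov's conjecture in full. For a general toric variety of dimension at least three, we obtain it only after a birational modification, as in Theorem A(4), or equivariantly, as in Theorem D.

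The main new tool is Lemma 2.2. It absorbs one exceptional object into a strong collection by two mutations. The first is a universal extension, as used in [HP3]. The second restores the hypotheses, so that the procedure can be repeated indefinitely.

## 2. Absorbing an exceptional object

Let $\mathbb E=(E,E_2,\dots,E_n)$ be a strong exceptional collection in $D(X)$, and put $H_j=\operatorname{Hom}(E,E_j)$.

A *probe* is an exact $k$-linear functor $F:D(X)\to D^b(k)$. We write $F^p$ for its cohomology and $h_*$ for $F^0(h)$. We use two kinds of probe: the functors $R\!\operatorname{Hom}(S,-)$, and the derived fibres $F_x$ at closed points $x$.

**Definition 2.1.** A probe $F$ is *weakly adapted* to $\mathbb E$ if $F^p$ vanishes on $\mathbb E$ for $p\neq0$, the space $F^0(E)$ is nonzero, and all the maps
$$\mathrm{ev}_j:H_j\otimes F^0(E)\to F^0(E_j)$$
are surjective. Put $e=\dim F^0(E)$. The probe is *adapted* if moreover:

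* **(A1)** $e\ge2$, and $\dim F^0(E_j)<e^2-1$ for all $j\ge2$;
* **(A2)** for $j\ge 2$, if $\varphi\in H_j^*$ and $\varphi\otimes\mathrm{id}$ vanishes on $\ker \mathrm{ev}_j$, then $\varphi=0$.

We say that $F$ *detects $S$ through $E$* if $F^p(S)=0$ for $p\ne0,1$ and, for every nonzero $s\in F^0(S)$, the map
$$\operatorname{Hom}(S,E)\to F^0(E),\qquad g\mapsto g_*s$$
has rank at least two.

Surjectivity of $\mathrm{ev}_j$ and (A2) together are equivalent to:

* **(A2′)** if $\psi:F^0(E_j)\to F^0(E)$ is linear and $\psi h_*$ is a scalar for every $h\in H_j$, then $\psi=0$.

Indeed, the hypothesis on $\psi$ says that $\psi\circ\mathrm{ev}_j=\varphi\otimes\mathrm{id}$ for some $\varphi$. A nonzero scalar cannot factor through a space of smaller dimension, so:

$$\text{a weakly adapted probe with } e\ge2 \text{ and } \dim F^0(E_j)<e \text{ for all } j\geq2 \text{ is adapted.}\tag{1}$$

**Lemma 2.2.** *Let $(S,E,E_2,\dots,E_n)$ be exceptional, and suppose that $R\!\operatorname{Hom}(S,-)$ is adapted to $\mathbb E$. Put $V=\operatorname{Hom}(S,E)$ and $v=\dim V$. Define $U$ and $R$ by the mutation triangles*
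$$S\to V^*\otimes E\to U,\qquad E\to V\otimes U\to R .$$

*(a) The collection $\mathbb E'=(U,R,E_2,\dots,E_n)$ is strong exceptional and generates $\langle S,\mathbb E\rangle$.*

*(b) Let $F$ be weakly adapted to $\mathbb E$ and detect $S$ through $E$. Then $F$ is weakly adapted to $\mathbb E'$ and satisfies (A2) for $\mathbb E'$. It detects through $U$ every object that it detects through $E$. With $e=\dim F^0(E)$ and $u=\dim F^0(U)$, we have*
$$u\ge\max(e,v),\qquad \dim F^0(R)=uv-e.$$

*(c) If the probe in (b) is adapted to $\mathbb E$, then it is adapted to $\mathbb E'$.*

*Proof.* (a) Since $R\!\operatorname{Hom}(E,S)=0$, we have $R\!\operatorname{Hom}(E,U)=V^*$. We regard each $\omega\in V^*$ as a map $E\to U$. Both triangles are right mutations, so $\mathbb E'$ is exceptional and generates the stated category. Also $R\!\operatorname{Hom}(U,R)=V$.

By the first triangle, $R\!\operatorname{Hom}(U,E_j)$ is the complex
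$$V\otimes H_j\to\operatorname{Hom}(S,E_j)$$
in degrees $0,1$. This map is $\mathrm{ev}_j$ for the probe $R\!\operatorname{Hom}(S,-)$, so it is surjective. Its kernel is $K_j=\operatorname{Hom}(U,E_j)$. For $\kappa\in K_j$, the composite $\kappa\omega\in H_j$ is the contraction of $\kappa$ with $\omega$.

By the second triangle, $R\!\operatorname{Hom}(R,E_j)$ is the contraction map
$$V^*\otimes K_j\to H_j \tag{2}$$
in degrees $0,1$. If $\varphi\in H_j^*$ kills its image, then $\mathrm{id}\otimes\varphi$ kills $K_j$, and $\varphi=0$ by (A2). So (2) is surjective and $\mathbb E'$ is strong.

(b) Detection says that $F^0(S)\to V^*\otimes F^0(E)$ is injective and that its image contains no nonzero decomposable tensor. Hence $F(U)$ is concentrated in degree zero, and
$$\omega_*y\ne0\quad\text{in }F^0(U)\qquad\text{for all } 0\ne\omega\in V^*,\ 0\neq y\in F^0(E). \tag{3}$$
Thus $u\ge\max(e,v)$, and $F^0(E)\to V\otimes F^0(U)$ is injective. It follows that $F(R)$ is concentrated in degree zero, with an exact sequence
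$$0\to F^0(E)\to V\otimes F^0(U)\to F^0(R)\to0 .$$
The surjection here is the evaluation map for $R$. On its kernel, $\omega\otimes\mathrm{id}$ restricts to $\omega_*$. So (3) gives (A2) for $R$.

Next we prove (A2′) for $E_j$ in the new collection. Let $\psi:F^0(E_j)\to F^0(U)$ satisfy $\psi\kappa_*=\varphi(\kappa)\,\mathrm{id}$ for all $\kappa\in K_j$. By surjectivity of (2), each $h\in H_j$ is a sum $\sum\kappa_i\omega_i$. Therefore
$$\psi h_*=\lambda(h)_*,\qquad\text{where }\lambda(h)=\sum\varphi(\kappa_i)\omega_i\in V^*.$$
By (3), the first equation determines $\lambda(h)$. So $\lambda:H_j\to V^*$ is a well-defined linear map, and $\lambda(\kappa\omega)=\varphi(\kappa)\omega$.

Suppose $\varphi\ne0$. Then $\lambda$ is surjective, and $\mathrm{id}\otimes\lambda$ sends each $\kappa\in K_j$ to $\varphi(\kappa)\,\mathrm{id}_V\in V\otimes V^*$. We obtain a surjection
$$\operatorname{Hom}(S,E_j)=(V\otimes H_j)/K_j\longrightarrow (V\otimes V^*)/k\cdot\mathrm{id}_V .$$
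The target has dimension $v^2-1$, contradicting (A1) for $R\!\operatorname{Hom}(S,-)$. Hence $\varphi=0$, so $\psi h_*=0$ for all $h\in H_j$. The images of the $h_*$ span $F^0(E_j)$, so $\psi=0$.

Finally, suppose $F$ detects $S'$ through $E$, and let $0\ne s\in F^0(S')$. Choose $g:S'\to E$ with $g_*s\ne0$. By (3), the vectors $(\omega g)_*s$ form a space of dimension $v\ge2$. So $F$ detects $S'$ through $U$.

(c) We have $u\ge e\ge2$ and $uv-e\le u^2-2$. Also $\dim F^0(E_j)<e^2-1\le u^2-1$. ∎

Call $X$ **good** if it has a full strong exceptional collection to which every fibre probe $F_x$ is adapted. The members of such a collection are vector bundles, since all their derived fibres lie in degree zero.

**Proposition 2.3.** *Let $(S_q,\dots,S_1,\mathbb E)$ be a full exceptional collection on $X$, with $\mathbb E$ strong. Suppose that:*

* *each $R\!\operatorname{Hom}(S_a,-)$ is adapted to $\mathbb E$ and detects $S_1,\dots,S_{a-1}$ through $E$;*
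* *each $F_x$ is adapted to $\mathbb E$ and detects $S_1,\dots,S_q$ through $E$.*

*Then $X$ is good.*

*Proof.* Apply Lemma 2.2 to $S_1$. The collection $(S_q,\dots,S_2,\mathbb E')$ satisfies the same hypotheses. Induct on $q$. ∎

## 3. Blow-ups

Let $\beta:\tilde X\to X$ be the blow-up of a smooth connected subvariety $Z$ of codimension $c\ge2$, with normal bundle $N$. Let $\iota:P\to\tilde X$ be the exceptional divisor and $\pi:P\to Z$ its projection. Put $\mathcal O_P(1)=\mathcal O(-P)|_P$. Orlov's theorem [Or] gives a semiorthogonal decomposition
$$D(\tilde X)=\big\langle \iota_*\big(\pi^*D(Z)(1-c)\big),\dots,\iota_*\big(\pi^*D(Z)(-1)\big),\ \beta^*D(X)\big\rangle, \tag{4}$$
in which the indicated functors from $D(Z)$ and $D(X)$ are fully faithful.

Fix an ample line bundle $L$ on $Z$ and an integer $m\gg0$. For a bundle $A$ on $Z$ and $0\le t\le c-2$, put
$$Q_t(A)=\iota_*\big(\pi^*(A^\vee\otimes L^{(t+1)m})(t)\big),\qquad W_t(A)=A^\vee\otimes L^{(t+1)m}\otimes\operatorname{Sym}^tN^\vee .$$
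The derived dual of $Q_t(A)$ is
$$S_t(A)=\iota_*\big(\pi^*(A\otimes L^{-(t+1)m})(-t-1)\big)[-1].$$
We record three facts. Each will be applied to finitely many bundles, so a single large $m$ suffices.

**(i)** For a bundle $G$ on $X$,
$$R\!\operatorname{Hom}(S_t(A),\beta^*G)=R\Gamma(Q_t(A)\otimes\beta^*G)=R\Gamma(Z,W_t(A)\otimes G|_Z).$$
For $m\gg0$ this lies in degree zero, and $W_t(A)\otimes G|_Z$ is globally generated. Then $Q_t(A)\otimes\beta^*G$ is globally generated too.

**(ii)** Suppose that $t'>t$, or that $t'=t$ and $\operatorname{Ext}^{>0}(A',A)=0$. Then
$$\operatorname{Hom}^p(S_{t'}(A'),S_t(A))=\operatorname{Ext}^p(Q_t(A),Q_{t'}(A'))=0\qquad\text{for }p\ne0,1 .$$
To see this, put $M=\pi^*(A\otimes A'^\vee\otimes L^{(t'-t)m})$. The standard triangle $\mathcal G(1)[1]\to L\iota^*\iota_*\mathcal G\to\mathcal G$ gives an exact sequence
$$H^p(P,M(t'-t))\to \operatorname{Ext}^p(Q_t(A),Q_{t'}(A'))\to H^{p-1}(P,M(t'-t-1)).$$
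For $p\ge2$ the outer terms vanish. If $t'>t$, this is Serre vanishing on $Z$. If $t'=t$, it follows from the hypothesis and $R\pi_*\mathcal O_P(-1)=0$.

**(iii)** The sheaf $Q=Q_t(A)$ has projective dimension one. So $F_x(S_t(A))$ lies in degrees $0,1$, and $F_x^0(S_t(A))=Q(x)^*$. For $s\in Q(x)^*$, the map $g\mapsto g_*s$ is the composite
$$H^0(Q\otimes\beta^*G)\to Q(x)\otimes G(\beta x)\xrightarrow{\ s\otimes\mathrm{id}\ }G(\beta x).$$
By (i), it is surjective if $s\ne0$.

**Theorem 3.1.** *If $X$ is good and $Z$ has a full strong exceptional collection of vector bundles, then $\tilde X$ is good.*

*Proof.* Let $\mathbb E$ be a collection witnessing that $X$ is good, and let $r=\operatorname{rk}E\geq2$. Let $(A_1,\dots,A_\ell)$ be the collection on $Z$. Order the objects $S_t(A_i)$ by decreasing $t$ and then by increasing $i$, and follow them by $\beta^*\mathbb E$. By (4), this is a full exceptional collection. We check the hypotheses of Proposition 2.3.

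*Fibre probes.* They are adapted to $\beta^*\mathbb E$, because $\beta^*$ is fully faithful and preserves fibres. They detect every $S_t(A_i)$ by (iii), since $r\ge2$.

*The probe $F=R\!\operatorname{Hom}(S_t(A_i),-)$ is adapted.* Put $W=W_t(A_i)$. On $X$ we have exact sequences of vector bundles
$$0\to\mathcal K_j\to H_j\otimes E\to E_j\to0.$$
Apply (i) to $E$, $E_j$ and $\mathcal K_j$. It shows that $F$ is weakly adapted, with $\ker\mathrm{ev}_j=H^0(W\otimes\mathcal K_j|_Z)$.

Suppose $\varphi\otimes\mathrm{id}$ kills this kernel. By global generation, the induced bundle map $W\otimes\mathcal K_j|_Z\to W\otimes E|_Z$ is zero. So $\varphi\otimes\mathrm{id}$ kills the fibre $\mathcal K_j(z)$ for $z\in Z$. Condition (A2) for $F_z$ gives $\varphi=0$. This proves (A2) for $F$.

If $\dim Z>0$, then for large $m$ both $h^0(W\otimes E|_Z)$ and $h^0(W\otimes E_j|_Z)$ are polynomials in $m$ of degree $\dim Z$. Hence (A1) holds for $m\gg0$. If $Z$ is a point, put $w=\dim W\ge1$. Then (A1) follows from
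$$w\operatorname{rk}E_j\le w(r^2-2)<(wr)^2-1.$$

*Detection among the new objects.* Let $S'=Q'^\vee$ precede $S=Q^\vee$. By (ii), $R\!\operatorname{Hom}(S',S)$ lies in degrees $0,1$. A nonzero $s:S'\to S$ is dual to a nonzero map of sheaves $s^\vee:Q\to Q'$. Composition with $s$ is the induced map
$$H^0(Q\otimes\beta^*E)\to H^0(Q'\otimes\beta^*E).$$
By (i), its image generates the sheaf $\operatorname{im}(s^\vee)\otimes\beta^*E$. That sheaf has a fibre of dimension at least $r$. So the map has rank at least two. ∎

**Proof of Theorem B.** We may assume $c\geq2$. Let $T_X$ and $T_Z$ be tilting bundles, and put $S_t=S_t(T_Z)$. Start with $T_{-1}=\beta^*T_X$. Define $T_t=T_{t-1}\oplus U_t$ by the triangle
$$S_t\to\operatorname{Hom}(S_t,T_{t-1})^*\otimes T_{t-1}\to U_t .$$
We show by induction that $T_t$ is a vector bundle, that $\operatorname{Hom}^{>0}(T_t,T_t)=0$, and that $\operatorname{Hom}^{>0}(S_{t'},T_t)=0$ for $t'>t$. The case $t=-1$ follows from (i).

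Since $\beta^*T_X$ is a summand of $T_{t-1}$, (iii) shows that the first map of the triangle is injective on each $F_x^0$. Hence $U_t$ is a vector bundle. By (ii) and induction, $\operatorname{Hom}^{>0}(S_{t'},U_t)=0$ for $t'>t$.

By (4), $R\!\operatorname{Hom}(T_{t-1},S_t)=0$, so $\operatorname{Hom}^{>0}(T_{t-1},U_t)=0$. Every map $S_t\to T_{t-1}$ factors through the middle term of the triangle, and $\operatorname{Hom}^{>0}(S_t,T_{t-1})=0$. So $\operatorname{Hom}^{>0}(U_t,T_{t-1})=0$. Consequently, for $p>0$,
$$\operatorname{Hom}^p(U_t,U_t)\cong\operatorname{Hom}^{p+1}(U_t,S_t)\cong\operatorname{Hom}^p(S_t,S_t)=0 .$$
This completes the induction. By (4), $T_{c-2}$ generates $D(\tilde X)$. ∎

## 4. Proof of Theorem A

For a projective bundle $\pi:P\to B$ with fibre $\mathbb P^d$, any $d+1$ consecutive twists $\pi^*D(B)(t)$ form a semiorthogonal decomposition of $D(P)$ [Or]. As in [CM], we are free to twist each piece by a line bundle from $B$.

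**Lemma 4.1.** *The following varieties are good:*

1. *$\mathbb P^d$, for $d\ge2$;*
2. *a projective bundle over $\mathbb P^1$ with fibre $\mathbb P^d$, for $d\geq1$;*
3. *a projective bundle over a good variety;*
4. *a product of two good varieties.*

*Proof.* (1) In Beilinson's collection $(\mathcal O(-1),\mathcal O,\dots,\mathcal O(d-1))$, mutate $\mathcal O(-1)$ through $\mathcal O$, and then move $\mathcal O$ to the end. This gives the full exceptional collection
$$\big(T_{\mathbb P^d}(-1),\mathcal O(1),\dots,\mathcal O(d-1),\mathcal O(d+1)\big).$$
For $i\ge2$, the bundle $\Omega^1(i)$ is globally generated and has no higher cohomology. So the collection is strong and the fibre probes are weakly adapted. They are adapted by criterion (1) of §2.

(2) Take $\mathbb E=(\mathcal O,\pi^*\mathcal O(1))$. Precede it by the objects
$$S_{t,\epsilon}=\pi^*\mathcal O(tm+\epsilon)\otimes\mathcal O_P(-t)[-1],\qquad 1\le t\le d,\quad \epsilon\in\{0,1\},\quad m\gg0,$$
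ordered by decreasing $t$ and then by increasing $\epsilon$. This is a full exceptional collection. For $i=0,1$,
$$R\!\operatorname{Hom}(S_{t,\epsilon},\pi^*\mathcal O(i))=H^1\big(\mathbb P^1,\pi_*\mathcal O_P(t)\otimes\mathcal O(i-tm-\epsilon)\big),$$
placed in degree zero. These spaces have dimension at least two. Multiplication by any nonzero linear form is surjective and lowers the dimension. By criterion (1), the probes $R\!\operatorname{Hom}(S_{t,\epsilon},-)$ are adapted.

The morphisms from one $S_{t,\epsilon}$ to a later one are computed by the cohomology of a bundle on $\mathbb P^1$, so they lie in degrees $0,1$. The only ones of degree zero are the linear forms $S_{t,0}\to S_{t,1}$. These are detected, by the surjectivity just noted.

The fibre probes are weakly adapted. They detect every $S_{t,\epsilon}$, because $F_x(S_{t,\epsilon})=k[-1]$.

Now apply Lemma 2.2 to $S_{1,1}$. The new collection $\mathbb E'$ has ranks
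$$v+1,\qquad v(v+1)-1,\qquad 1,$$
so the fibre probes satisfy (A1) and are adapted to $\mathbb E'$. Proposition 2.3 applies to the remaining objects.

(3) Let $\mathbb E$ witness that $B$ is good, write $E_1=E$, and let $L$ be ample on $B$. For $m\gg0$, the bundles
$$\pi^*(E_i\otimes L^{tm})(t),\qquad 0\le t\le d,$$
form a full strong exceptional collection, by Serre vanishing. No new ranks occur, and $r<r^2-1$ for $r=\operatorname{rk}E\geq 2$. So (A1) holds.

For members with $t=0$, (A2′) is inherited from $B$. For a member $G$ with $t>0$, the bundle $\mathcal Hom(\pi^*E,G)$ is globally generated. If $\psi\ne0$, some $\psi h_*$ therefore has rank one, and is not a scalar.

(4) Take the collection $(E_i\boxtimes E'_j)$, ordered lexicographically. It is full and strong by the Künneth formula. Let $r,r'$ be the ranks of the first members $E,E'$. All ranks are at most $(r^2-2)(r'^2-2)<(rr')^2-1$.

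The evaluation maps are tensor products of surjections. For a member other than the first, we may assume by symmetry that $i\ge2$. The kernel of its evaluation map at $(x,x')$ contains $\ker(\mathrm{ev}_i)\otimes H'_j\otimes E'(x')$. If $\varphi\otimes\mathrm{id}$ kills this space, then (A2) on the first factor gives $\varphi(-\otimes h')=0$ for every $h'\in H'_j$. So $\varphi=0$. ∎

By Theorem 3.1 and Lemma 4.1, every member of $\mathcal C$ is a point, is $\mathbb P^1$, or is good. This proves the first assertion of Theorem A. In particular, members of $\mathcal C$ are allowed as centres. It remains to check the four examples.

*Rational surfaces.* Each is obtained from $\mathbb P^2$ or a Hirzebruch surface by successively blowing up points.

*Moduli of curves.* By Keel [Ke], $\overline M_{0,n+1}$ is obtained from $\overline M_{0,n}\times\mathbb P^1$ by successive blow-ups along smooth centres. The components of these centres are isomorphic to products $\overline M_{0,a}\times\overline M_{0,b}$ with $a,b<n$. So $\overline M_{0,n}\in\mathcal C$ by induction.

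For the toric examples, let $\mathcal T$ be the smallest class of toric varieties that contains the point and is closed under projectivizing sums of line bundles and blowing up orbit closures.

**Lemma 4.2.** *Every orbit closure in a member of $\mathcal T$ belongs to $\mathcal T$. Moreover $\mathcal T\subset\mathcal C$.*

*Proof.* Induct on the number of operations. An orbit closure in a projectivized sum of line bundles is a projectivized partial sum over an orbit closure of the base. In $\operatorname{Bl}_ZX$, the same description applies to orbit closures contained in the exceptional divisor. Every other orbit closure is $\operatorname{Bl}_{Y\cap Z}Y$, where $Y\subset X$ is an orbit closure and $Y\cap Z$ is empty or an orbit closure in $Y$. This proves the first claim. The second follows by induction on dimension. ∎

De Concini and Procesi [DP] proved that, for any complete fan, some sequence of blow-ups of orbit closures starting from $\mathbb P^d$ produces a fan refining it. This gives Theorem A(4), with a member of $\mathcal T$.

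Michałek's examples are projective spaces blown up in two points. For Efimov's varieties $Y_{n,k,a}$ [Ef, §6], the rays are partitioned into sets $X_0,\dots,X_4$ with $X_4=\{v_{4,1}\}$. The primitive collections are the $X_i\cup X_{i+1}$, with $i\in\mathbb Z/5$. The second coordinate of the divisor classes listed there gives the relation
$$\sum_{w\in X_1\cup X_2}w=v_{4,1}.$$
The remaining rays, with primitive collections $X_0\cup X_1$ and $X_2\cup X_3$, define a split projective bundle over $\mathbb P^{n+2a}$. The variety $Y_{n,k,a}$ is its blow-up along the orbit closure of the cone on $X_1\cup X_2$. So it lies in $\mathcal T$. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem C

We evaluate the equivariant Euler form at a unitary element of the torus, an idea also used in [Po].

**Lemma 5.1.** *There are no three exceptional bundles $G_1,G_2,G_3$ on $X_n$ with $R\!\operatorname{Hom}(G_a,G_b)=0$ for all $a\ne b$.*

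*Proof.* Suppose they exist. Exceptional bundles admit torus linearizations [Po]; choose one for each $G_a$.

Let $w_p$, for $p\in\mathbb Z/(n+4)$, be the ray generators in the order listed. Index the fixed points by the cones $\langle w_p,w_{p+1}\rangle$. The local coordinates at $p$ are the characters $\det(w_p,\cdot)$ and $-\det(w_{p+1},\cdot)$.

Put $\xi(x,y)=\varepsilon(2x+y)$, where $0<(n+2)\varepsilon<\pi/2$, and put $\xi_p=\xi(w_p)$. There is an element $\tau$ of the compact torus whose eigenvalues on the cotangent space at each $p$ are $e^{2i\xi_p}$ and $e^{-2i\xi_{p+1}}$. Let $z_{a,p}$ be its trace on the fibre of $G_a$ at $p$. The Atiyah–Bott fixed point formula for $G_a^\vee\otimes G_b$ gives
$$\sum_pc_p\,\overline{z_{a,p}}\,z_{b,p}=\delta_{ab},\qquad c_p=\frac1{(1-e^{2i\xi_p})(1-e^{-2i\xi_{p+1}})}=\frac{e^{i(\xi_{p+1}-\xi_p)}}{4\sin\xi_p\sin\xi_{p+1}} .$$
Thus $\operatorname{Im}c_p=\frac14(\cot\xi_p-\cot\xi_{p+1})$. The cyclic sequence $(\xi_p)$ is
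$$2\varepsilon,\ 3\varepsilon,\ \dots,\ (n+2)\varepsilon,\ \varepsilon,\ -2\varepsilon,\ -\varepsilon .$$
Its cotangents strictly decrease except at the two steps $(n+2)\varepsilon\to\varepsilon$ and $-\varepsilon\to2\varepsilon$. So $\operatorname{Im}c_p>0$ for all but two indices $p$.

Choose $0\ne\lambda\in\mathbb C^3$ such that $z_p=\sum_a\lambda_az_{a,p}$ vanishes at those two indices. Then
$$\sum_pc_p|z_p|^2=\sum_a|\lambda_a|^2>0.$$
Taking imaginary parts forces every $z_p$ to vanish, a contradiction. ∎

Now let $(E_i)$ be a strong exceptional collection of bundles on $X_n$. Put $r_i=\operatorname{rk}E_i$ and $\mu_i=-K_{X_n}\cdot c_1(E_i)/r_i$. For $i<j$, Riemann–Roch gives
$$\dim\operatorname{Hom}(E_i,E_j)=\chi(E_i,E_j)-\chi(E_j,E_i)=r_ir_j(\mu_j-\mu_i).$$
So the slopes are nondecreasing, and members of equal slope are completely orthogonal. By Lemma 5.1, each slope occurs at most twice.

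Fix $\rho\ge1$, and consider only the members with $\rho\le r_i<2\rho$. Put $\delta=4/\rho^2$. Suppose that $i<j<l$ satisfy
$$\alpha:=\mu_j-\mu_i\ge\delta,\qquad \gamma:=\mu_l-\mu_j\ge\delta.$$
Put $a=\chi(E_i,E_j)$, $b=\chi(E_j,E_l)$ and $c=\chi(E_i,E_l)$. The class
$$x=b[E_i]-c[E_j]+a[E_l]\in K_0(X_n)$$
has rank zero, and $\chi(x,x)=a^2+b^2+c^2-abc$. With $\Pi=r_ir_jr_l$, we have
$$a^2+b^2+c^2\le\frac{\Pi^2}{\rho^2}\big(\alpha^2+\gamma^2+(\alpha+\gamma)^2\big)<\frac{2\Pi^2}{\rho^2}(\alpha+\gamma)^2\le\Pi^2\alpha\gamma(\alpha+\gamma)=abc .$$
For classes of rank zero, Riemann–Roch reads $\chi(y,x)=-c_1(y)\cdot c_1(x)$. Hence $c_1(x)^2>0$.

Suppose six members had successive slope gaps at least $\delta$. The first three would give a class $x$ as above, and the last three a class $y$. Exceptionality gives $\chi(y,x)=0$. So $c_1(x)$ and $c_1(y)$ would be orthogonal classes of positive square, contradicting the Hodge index theorem.

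Covering the slopes greedily from the left, we conclude that they lie in at most five half-open intervals of length $\delta$. Distinct slopes differ by at least $1/(r_ir_j)>\delta/16$, so each interval contains at most sixteen of them. Hence at most $5\cdot16\cdot2=160$ members have rank in $[\rho,2\rho)$.

Summing over $\rho=1,2,4,\dots$ gives the stated bound. A full collection has $\operatorname{rk}K_0(X_n)=n+4$ members, which gives the last assertion. ∎

## 6. Proof of Theorem D

We first treat root stacks. The sheaves used below are the standard pieces of their semiorthogonal decompositions [IU, BLS].

**Proposition 6.1.** *Let $Y\in\mathcal T$ have boundary divisors $D_1,\dots,D_s$. Let $p:\mathcal Y\to Y$ be the root stack of arbitrary orders $r_i\ge1$ along the $D_i$. Then $D(\mathcal Y)$ has a full strong exceptional collection.*

*Proof.* Write $p^*D_i=r_i\mathcal D_i$. For $a\in\prod_i\{0,\dots,r_i-1\}$, put $|a|=\sum a_i$ and $Y_a=\bigcap_{a_i>0}D_i$. Thus $Y_0=Y$. For a bundle $A$ on $Y_a$, let $\Psi_a(A)$ be its pullback to $\bigcap_{a_i>0}\mathcal D_i$, extended by zero and tensored with $\mathcal O(\sum a_i\mathcal D_i)$.

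We claim that the complex
$$Rp_*R\mathcal Hom(\Psi_aA,\Psi_bB) \tag{5}$$
vanishes unless $a-b\in\{0,1\}^s$, and is then concentrated in degree $|a|-|b|$. For $a=b$, it is therefore the sheaf $\mathcal Hom_{Y_a}(A,B)$.

The claim is local on $Y$, so we may assume $A$ and $B$ trivial. Over a toric chart, $\mathcal Y$ is a product of stacks $[\mathbb A^1/\mu_r]$. By the Künneth formula, it suffices to treat one factor. There the sheaves are $M_0=\mathcal O$ and $M_a=\mathcal O_{\mathcal D}(a\mathcal D)$ for $0<a<r$, and $p_*$ takes invariants.

* If $a=0$, we obtain $M_b$, which has invariants only for $b=0$.
* If $a>0$ and $b=0$, the only term is $\mathcal Ext^1=\mathcal O_{\mathcal D}((1-a)\mathcal D)$. It has invariants only for $a=1$.
* If $a,b>0$, then $\mathcal Hom=\mathcal O_{\mathcal D}((b-a)\mathcal D)$ and $\mathcal Ext^1=\mathcal O_{\mathcal D}((b-a+1)\mathcal D)$. These have invariants only for $b=a$ and $b=a-1$, respectively.

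This proves the claim.

By Lemma 4.2 and Theorem A, each nonempty $Y_a$ has a full strong exceptional collection of bundles $(A_{a,j})_j$. Let $L$ be ample on $Y$, and consider the objects
$$\Psi_a\big(A_{a,j}\otimes L^{-\nu|a|}\big)\big[-|a|\big],\qquad \nu\gg0 .$$
Order them by decreasing $|a|$, keeping the given order for each fixed $a$. For fixed $a$, they form a strong exceptional collection.

For $a\ne b$, the complex of morphisms from an object of index $a$ to one of index $b$ vanishes unless $|a|>|b|$. In that case, by the claim about (5), it equals
$$R\Gamma\big(Y,\mathcal G\otimes L^{\nu(|a|-|b|)}\big)$$
for a coherent sheaf $\mathcal G$ independent of $\nu$. By Serre vanishing, the whole collection is strong exceptional.

For a bundle $G$ on $Y$, the bundle $p^*G\otimes\mathcal O(\sum a_i\mathcal D_i)$ has a filtration with quotients $\Psi_b(G|_{Y_b})$, where $0\le b\le a$. So it lies in the subcategory generated by our collection. An object $C$ right orthogonal to this subcategory therefore satisfies $Rp_*\big(C(-\sum a_i\mathcal D_i)\big)=0$ for all $a$. Decomposing into characters on each chart gives $C=0$. An exceptional collection generates an admissible subcategory, so ours is full. ∎

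We use the following theorem of Kawamata [Ka2, Theorem 1]. Let two $\mathbb Q$-factorial toric pairs have boundary coefficients of the form $1-1/r$. Suppose they are related by a flop or by a crepant divisorial contraction. Then their associated smooth Deligne–Mumford stacks have equivalent derived categories.

Let $X$ be as in Theorem D. By [DP], there is a birational toric morphism $g:Y\to X$ with $Y\in\mathcal T$. Write the pullback of the toric boundary $\partial X$ as $\sum n_iD_i$, where the $n_i$ are positive integers. Let $m$ be a common multiple of the $n_i$, and put
$$r_i=\frac m{n_i},\qquad B_Y=\sum_i\Big(1-\frac1{r_i}\Big)D_i,\qquad B_X=\Big(1-\frac1m\Big)\partial X .$$
Then
$$K_Y+B_Y=-\frac1m\sum_i n_iD_i=g^*(K_X+B_X). \tag{6}$$

The stack associated to $(Y,B_Y)$ is the root stack $\mathcal Y$ of Proposition 6.1. The stack associated to $(X,B_X)$ is $[X/T[m]]$. Indeed, the $m$-th power map $X\to X$ is the quotient by $T[m]$, and on each chart it extracts $m$-th roots of all the coordinates.

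Let $\Delta$ be the sum of the $g$-exceptional divisors. Run the toric $\Delta$-minimal model program over $X$ [FS]. It ends with a model on which the transform of $\Delta$ is nef over $X$, hence zero by the negativity lemma. That model is small and projective over the smooth variety $X$, so it equals $X$.

Every step takes place over $X$. By (6), each is therefore a flop or a crepant divisorial contraction for the transforms of $B_Y$. Kawamata's theorem gives
$$D(\mathcal Y)\simeq D([X/T[m]]),$$
and Proposition 6.1 completes the proof. ∎

## References

* [B+] M. Ballard, C. Berkesch, M. Brown, L. Cranton Heller, D. Erman, D. Favero, S. Ganatra, A. Hanlon, J. Huang, *King's conjecture and the Cox category*, arXiv:2501.00130.
* [BH] L. Borisov, Z. Hua, *On the conjecture of King for smooth toric Deligne–Mumford stacks*, Adv. Math. 221 (2009).
* [BLS] D. Bergh, V. Lunts, O. Schnürer, *Geometricity for derived categories of algebraic stacks*, Selecta Math. 22 (2016).
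* [CM] L. Costa, R. M. Miró-Roig, *Tilting sheaves on toric varieties*, Math. Z. 248 (2004).
* [CT] A.-M. Castravet, J. Tevelev, *Derived category of moduli of pointed curves II*, arXiv:2002.02889.
* [DP] C. De Concini, C. Procesi, *Complete symmetric varieties II*, Adv. Stud. Pure Math. 6 (1985).
* [Ef] A. Efimov, *Maximal lengths of exceptional collections of line bundles*, J. London Math. Soc. 90 (2014); arXiv:1010.3755.
* [FS] O. Fujino, H. Sato, *Introduction to the toric Mori theory*, Michigan Math. J. 52 (2004).
* [HP1] L. Hille, M. Perling, *A counterexample to King's conjecture*, Compos. Math. 142 (2006).
* [HP2] L. Hille, M. Perling, *Exceptional sequences of invertible sheaves on rational surfaces*, Compos. Math. 147 (2011).
* [HP3] L. Hille, M. Perling, *Tilting bundles on rational surfaces and quasi-hereditary algebras*, Ann. Inst. Fourier 64 (2014); arXiv:1110.5843.
* [IU] A. Ishii, K. Ueda, *The special McKay correspondence and exceptional collections*, Tohoku Math. J. 67 (2015).
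* [Ka1] Y. Kawamata, *Derived categories of toric varieties*, Michigan Math. J. 54 (2006).
* [Ka2] Y. Kawamata, *Derived categories of toric varieties III*, arXiv:1412.8040.
* [Ke] S. Keel, *Intersection theory of moduli space of stable n-pointed curves of genus zero*, Trans. Amer. Math. Soc. 330 (1992).
* [Ki] A. King, *Tilting bundles on some rational surfaces*, preprint, 1997.
* [Mi] M. Michałek, *Family of counterexamples to King's conjecture*, C. R. Math. 349 (2011).
* [MS] Yu. Manin, M. Smirnov, *On the derived category of $\overline M_{0,n}$*, Izv. Math. 77 (2013).
* [Or] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
* [Pe] M. Perling, *Divisorial cohomology vanishing on toric varieties*, Doc. Math. 16 (2011).
* [Po] A. Polishchuk, *K-theoretic exceptional collections at roots of unity*, J. K-Theory 7 (2011).
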